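# Distributed Degree Splitting with Constant Discrepancy in poly(log log n) Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Degree splitting asks for an orientation, or a red/blue coloring, of the edges of a graph that is nearly balanced at every vertex. The algorithms of Maus, Nolin and Schager (DISC 2026) reach discrepancy $\varepsilon\deg(v)+2$ in a number of rounds that is at least linear in $\varepsilon^{-1}$, and hence in the maximum degree $\Delta$ for constant discrepancy. We show that randomized algorithms need no dependence on $\varepsilon$ or $\Delta$ at all.

Our main result is a randomized LOCAL algorithm that orients any multigraph with discrepancy at most 2 at even-degree vertices and at most 3 at odd-degree vertices in $\operatorname{poly}(\log\log n)$ rounds. The undirected problem is solved with discrepancy at most 6 in the same time. As a function of $n$, this is an exponential improvement, and it is within a polynomial of the $\Omega(\log\log n)$ lower bound. More generally, the algorithm rounds any fractional flow with additive error less than 2 at every vertex.

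We also treat multi-way splitting. For every $k$, a simple graph can be split into $k$ subgraphs of maximum degree $\Delta/k+O(\log n)$ in $O(1)$ rounds, and of maximum degree $\Delta/k+O(1)$ in $\operatorname{poly}(\log\log n)$ rounds.

## 1 Introduction

This paper determines, up to a polynomial, the randomized LOCAL complexity of degree splitting with constant discrepancy. It is doubly logarithmic in the size of the network, whatever the degrees are.

**Model of computation [14].** In the LOCAL model, the $n$ vertices of a graph have unique identifiers and communicate with their neighbors in synchronous rounds. Neither message size nor local computation is restricted, and only rounds are counted. Our algorithms use private random bits and succeed with high probability (w.h.p.), that is, with probability at least $1-n^{-c}$ for any desired constant $c$.

**Degree splitting.** A *directed splitting* is an orientation of the edges. Its discrepancy at a vertex is the absolute difference between out-degree and in-degree. An *undirected splitting* colors each edge red or blue, and its discrepancy compares the two color degrees. Splittings are the standard way to halve degrees in distributed algorithms for matching and edge coloring [8, 10, 11, 13].

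**Which discrepancy is possible?** Euler tours give discrepancy at most 2, but they are global objects. Independent random choices are local, but they leave an error of order $\sqrt\Delta$. The Lovász Local Lemma (LLL) turns this into a guarantee of $O(\sqrt{\Delta\log\Delta})$ at every vertex. To go lower, the algorithms of [10, 15] decompose the graph into paths of length about $\varepsilon^{-1}$ and orient each path consistently. They pay for this length in the runtime.

**Degree splitting and the $\varepsilon^{-1}$ barrier.** Maus, Nolin and Schager [15] achieve discrepancy $\varepsilon\deg(v)+2$ in $O(\varepsilon^{-1}\log n)$ deterministic and $O(\varepsilon^{-1}10^{\log^*\varepsilon^{-1}}\log\log n)$ randomized rounds. They also show that extending a partial solution may force changes at distance $\Omega(\varepsilon^{-1}\log(n/\Delta))$. The known randomized lower bound, inherited from sinkless orientation [3], is only $\Omega(\log\log n)$.

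They pose two questions, both for deterministic algorithms. Is the factor $\varepsilon^{-1}$ necessary? Can one split into $k$ parts without an overhead that grows with $k$? We address both for randomized algorithms.

### 1.1 Our Contributions

Our main theorem removes the dependence on $\varepsilon$.

**Theorem 1.1.** *There is a randomized LOCAL algorithm that runs in $\operatorname{poly}(\log\log n)$ rounds and w.h.p. computes a directed splitting of any $n$-vertex multigraph with discrepancy at most 2 at every even-degree vertex and at most 3 at every odd-degree vertex. In the same time, one can compute an undirected splitting with discrepancy at most 6.*

Any constant discrepancy requires $\Omega(\log\log n)$ rounds, because on regular graphs of sufficiently large constant degree it yields a sinkless orientation [3]. The bound 2 is best possible, since discrepancy 0 on a cycle takes $\Omega(n)$ rounds.

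**Flow rounding.** Theorem 1.1 is a special case of a rounding theorem. For a directed multigraph and $x\in[0,1]^E$, let $\partial x(v)$ be the sum of $x$ over the edges leaving $v$ minus its sum over the edges entering $v$.

**Theorem 1.2.** *Given any $x\in[0,1]^E$, one can compute w.h.p. in $\operatorname{poly}(\log\log n)$ rounds a vector $X\in\{0,1\}^E$ with*
$$\lfloor\partial x(v)\rfloor-1\le\partial X(v)\le\lceil\partial x(v)\rceil+1\qquad\text{for every vertex }v.$$

A polylogarithmic error can be reached faster.

**Theorem 1.3.** *Given any $x\in[0,1]^E$, one can compute w.h.p. in $O(\log\log\Delta)$ rounds a vector $X\in\{0,1\}^E$ with $|\partial X(v)-\partial x(v)|\le\operatorname{poly}(\log n)$ for every $v$.*

**Multi-way splitting.** Recursive splitting into $k$ parts takes about $\log k$ levels. This overhead is avoidable when the aim is to reduce the maximum degree.

**Theorem 1.4.** *Let $G$ be a simple graph of maximum degree at most $\Delta$, and let $k\le\Delta$. W.h.p., its edges can be partitioned into $k$ parts such that every vertex has at most $\Delta/k+\kappa$ edges in each part, and every vertex of degree $\Delta$ has at least $\Delta/k-\kappa$. This takes*

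1. *$O(1)$ rounds for $\kappa=O(\log n)$, and*
2. *$\operatorname{poly}(\log\log n)$ rounds for $\kappa=O(1)$.*

**Implications for edge coloring.** At the price of $\varepsilon\Delta$ extra colors, edge coloring of simple graphs reduces in $\operatorname{poly}(\log\log n)$ rounds to the case of maximum degree $O(\varepsilon^{-1})$ (Corollary 5.3). The deterministic reduction in [15] takes $O(\varepsilon^{-1}\log^2\Delta\log n)$ rounds.

**Limitations.** All our algorithms are randomized and use large messages, so they do not settle the deterministic questions of [15]. Our additive constants for odd degrees and for undirected splitting are larger than the constants 1 and 2 obtained there. We have not optimized the exponent in $\operatorname{poly}(\log\log n)$.

**Open Problem I: Exact complexity.** Can constant discrepancy be achieved in $O(\log\log n)$ rounds?

**Open Problem II: Higher rank.** In Theorem 1.2 every variable occurs in two constraints. If it occurs in a constant number $t$ of linear constraints, can a Beck–Fiala-type error $O_t(1)$ still be achieved in $\operatorname{poly}(\log\log n)$ rounds?

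### 1.2 Related Work

**Degree splitting.** Distributed splitting goes back to Hańćkowiak, Karoński and Panconesi [13]. Ghaffari and Su [11] gave guarantees at all vertices, and Ghaffari, Hirvonen, Kuhn, Maus, Suomela and Uitto [10] made the dependence on $\varepsilon^{-1}$ nearly linear. The closest work to ours is [15], whose algorithm we use once the degrees are $\operatorname{poly}(\log\log n)$.

LLL-based splitting was developed in [6, 12]. Flin, Ghaffari, Halldórsson, Maus and Nolin [9] recently solved every LLL instance with a sufficiently strong polynomial criterion in $\operatorname{poly}(\log\log n)$ rounds. Their theorem is our second subroutine. Applied directly to random orientations, it gives discrepancy $O(\sqrt{\Delta\log\Delta})$.

Constant discrepancy in $\operatorname{poly}(\log n)$ rounds follows by removing short cycles [4, 16] and applying [10] to the remainder. We know of no earlier algorithm that reaches discrepancy $o(\sqrt\Delta)$ in sublogarithmic time on all graphs.

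**Rounding.** Several of our ingredients are known. Rounding a flow bit by bit through balanced orientations is due to Cohen [5], and Fischer [8] used this approach for distributed matching. The pairwise dependent rounding in Section 3.3 is that of Srinivasan [17]. Random signing followed by an electrical-flow correction appears in sequential Eulerian sparsification [7]. Sampling centers to handle locally dense parts is familiar from spanner constructions [1]. Expansion has been used to obtain balanced orientations of infinite non-amenable graphs [2]. Our new step is to show that, after one round of local cycle cancelling, a correction of radius two is accurate enough on every graph.

### 1.3 Our Algorithm in a Nutshell

Suppose for now that $G$ is simple and $D$-regular.

**Round and diffuse.** Keep a sparse random set of edges fractional, and orient the others at random. Each vertex gets an error of about $\sqrt D$, which it distributes evenly over its fractional edges. Errors at different vertices are almost independent, so they cancel when they are averaged. If two such steps average over many more than $D$ vertices, the remaining error is $D^{-\Omega(1)}$, far below one.

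**Why is diffusion not enough?** In a long chain of cliques, two steps reach only $O(D)$ vertices. However, this kind of failure requires many closed walks of length four, and flow can be pushed around a cycle with no error. We let sampled centers cancel the cycles near them. What remains is the union of two graphs on which diffusion works.

**Irregular degrees.** A vertex of low degree cannot dilute an error, so it rounds its edges in a way that creates none. This may leave it with one fractional edge, which we set aside.

**Towards constant discrepancy.** One stage reduces the fractional degree from $D$ to $D^{1-\Omega(1)}$. After $O(\log\log\Delta)$ stages, the total error is at most $1/32$, and each vertex is responsible for only $O(\log\log\Delta)$ fractional edges. At this density we can afford the algorithm of [15].

## 2 Preliminaries

### 2.1 Graph Notation

Graphs have no loops, and all vertices know $n$ and $\Delta$. Every edge has a reference direction. A *flow* is a vector $x\in[0,1]^E$, and $\partial x(v)$ is its *net flow* at $v$. An edge is *fractional* if $0<x_e<1$. To *transfer $t$ from $v$ to $w$* along an edge $e=vw$ is to change $x_e$ by $\pm t$ so that $\partial x(v)$ decreases by $t$ and $\partial x(w)$ increases by $t$.

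Reversing an edge and replacing $x_e$ by $1-x_e$ shifts net flows by constants, so it does not affect rounding errors. If a vertex is split into copies, its net flow is the sum of theirs.

An edge set is *$a$-charged* if each of its edges is assigned ("charged") to one of its endpoints, and no vertex receives more than $a$ edges. The other endpoint is the *free* endpoint. Our algorithms always know these assignments.

In a simple graph $F$, let $\operatorname{codeg}_F(v,w)=|N_F(v)\cap N_F(w)|$, ignoring directions. The number of closed walks of length four at $w$ is
$$W_F(w)=\sum_{v}\operatorname{codeg}_F(v,w)^2,$$
where the sum includes $v=w$.

Throughout, $\delta=1/200$, and $D_0$ is a sufficiently large absolute constant.

### 2.2 Subroutines

**Observation 2.1 (Cycle cancelling).** *For any edge set $S$, a flow can be changed on $S$, with no change in any net flow, so that the fractional edges of $S$ form a forest. This forest can be 1-charged.*

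*Proof.* While there is a cycle of fractional edges, push flow around it until an edge becomes integral. Then root each tree and charge each edge to its child endpoint. ∎

**Theorem 2.2 ([9, Theorem 1.1]).** *Consider $n$ events determined by independent variables, with probabilities at most $p$ and dependency degree at most $d\ge2$. If $pd^{1000}<1$, an assignment avoiding all events can be found w.h.p. in $\operatorname{poly}(\log\log n)$ LOCAL rounds on the dependency graph.*

**Corollary 2.3.** *Let $F$ have maximum degree at most $D$, where $D\ge D_0$, and place independent random variables at its vertices. Suppose each vertex has a bad event of probability at most $\exp(-D^\delta)$ that depends only on variables within distance 3. Then all bad events can be avoided w.h.p. in $\operatorname{poly}(\log\log n)$ rounds. If $D\ge(\ln n)^{2/\delta}$, sampling the variables once suffices.*

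*Proof.* The dependency degree is at most $2D^6$, so Theorem 2.2 applies. The last claim is a union bound. ∎

**Theorem 2.4 ([15]).** *For every $\varepsilon>0$, a directed splitting with discrepancy at most $\varepsilon\deg(v)+1$ at odd-degree vertices and $\varepsilon\deg(v)+2$ at even-degree vertices can be computed w.h.p. in $O(\varepsilon^{-1}10^{\log^*\varepsilon^{-1}}\log\log n)$ rounds.*

For maximum degree $B$, we take $\varepsilon=1/(B+1)$. This gives discrepancy 1 at odd-degree vertices and at most 2 at even-degree vertices in $O(B^2\log\log n)$ rounds. The same holds for multigraphs, after orienting pairs of parallel edges in opposite directions.

All our virtual graphs have $\operatorname{poly}(n)$ nodes. Subroutine failures are absorbed into a final union bound.

## 3 Directed Degree Splitting

We now prove Theorems 1.2 and 1.3 and the directed part of Theorem 1.1.

### 3.1 High-Level Overview

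The algorithm repeats the following degree reduction. Edges that it *parks* keep their values until the last step.

**Lemma 3.1 (One stage).** *Let $x$ be a flow on a simple graph of maximum degree at most $D$, where $D\ge D_0$. With $O(1)$ rounds and $O(1)$ applications of Corollary 2.3, one can compute a flow $x'$ and a 1200-charged set of parked edges such that*

- *$|\partial x'(v)-\partial x(v)|\le D^{-\delta}$ for every $v$, and*
- *the fractional edges of $x'$ that are not parked form a graph of maximum degree at most $D^{1-\delta/2}$.*

We prove this lemma in Sections 3.2 and 3.3. The last step is described in Section 3.4.

### 3.2 Cancelling Short Cycles

**Lemma 3.2.** *Let $x$ be a flow on a simple graph $F$ of maximum degree at most $D$, where $D\ge D_0$. With $O(1)$ rounds and one application of Corollary 2.3, one can change $x$ without changing any net flow, and partition its fractional edges into graphs $F_1$ and $F_2$, such that*

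- *$W_{F_1}(w)\le2D^{2.8}$ for every $w$, and*
- *$F_2$ is $4\sqrt D$-charged.*

*Proof.* Call $v$ and $w$ *partners* if $\operatorname{codeg}_F(v,w)\ge D^{0.8}$. A vertex may be its own partner. Since $\sum_v\operatorname{codeg}_F(v,w)\le D^2$, each vertex has at most $D^{1.2}$ partners. Call an edge $wa$ *dense at $w$* if at least $D^{0.8}$ neighbors of $a$ are partners of $w$.

Let $F_1$ consist of the fractional edges that are dense at neither endpoint. If $wa\in F_1$, then fewer than $D^{0.8}$ neighbors of $a$ have codegree at least $D^{0.8}$ with $w$. Hence
$$W_{F_1}(w)\le\sum_{a\in N_{F_1}(w)}\ \sum_{v\in N_F(a)}\operatorname{codeg}_F(v,w)\le D\,(D^{0.8}\cdot D+D\cdot D^{0.8})=2D^{2.8}.$$

To handle the dense edges, make each vertex a *center* with probability $D^{-0.7}$. The bad event at $w$ is that one of the following holds:

1. For some edge $wa$ that is dense at $w$, no center is both a neighbor of $a$ and a partner of $w$.
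2. More than $4\sqrt D$ centers are neighbors or partners of $w$.

The first has probability at most $D\exp(-D^{0.1})$. The count in the second has mean at most $2\sqrt D$, so that event has probability $\exp(-\Omega(\sqrt D))$ by Lemma A.1. Both depend only on vertices within distance 2, and Corollary 2.3 avoids them.

Assign every dense edge to one center provided by the first condition. Each endpoint of an edge assigned to a center $c$ is a neighbor or a partner of $c$, and so lies within distance 2 of $c$. Every center applies Observation 2.1 to its own edges. These edge sets are disjoint, so the centers can work in parallel.

Let $F_2$ be the union of the resulting forests. Each vertex meets at most $4\sqrt D$ of them and is charged at most once in each. ∎

### 3.3 Diffusing the Rounding Error

Set $\theta=D^{-\delta}$. We first treat flows whose values are not too small.

**Lemma 3.3.** *Let $F$ be a simple graph of maximum degree at most $D$, where $D\ge D_0$, with $W_F(w)\le2D^{2.8}$ for all $w$. Let $z\in[\theta^2,1/2]^{E(F)}$. With $O(1)$ rounds and two applications of Corollary 2.3, one can compute a flow $z'$ and a 1-charged set of parked edges such that, for every vertex $w$:*

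1. *$|\partial z'(w)-\partial z(w)|\le5D^{-2\delta}$.*
2. *At most $2D^{1-\delta}$ edges at $w$ are fractional and not parked.*
3. *If all entries of $z$ are at most $\theta$, then at most $2D^{1-\delta}$ edges at $w$ have $z'_e=1$.*

*Proof.* Call a vertex *high* if its degree is at least $D^{1-\delta}$, and *low* otherwise.

**The reserve.** Put each edge into a subgraph $H$ with probability $\theta$. By Lemma A.1 and Corollary 2.3, we can choose $H$ so that
$$\deg_H(v)\le2D^{1-\delta}\ \text{ for all }v,\qquad\deg_H(v)\ge\tfrac12D^{1-2\delta}\ \text{ for all high }v.\tag{1}$$
From now on $H$ is fixed. Call $a$ a *relay* if $\deg_H(a)\ge D^{1-10\delta}$.

**Random rounding.** We round the edges outside $H$ that have a high endpoint. An edge $e$ between two high vertices independently becomes 1 with probability $z_e$, and 0 otherwise.

An edge between a low and a high vertex is handled by its low endpoint $v$, independently of all other low vertices. For two such fractional edges $e,f$ at $v$, there is a sign $s$ such that adding $t$ to $e$ and $st$ to $f$ preserves the net flow at $v$. The values of $t$ that keep both edges in $[0,1]$ form an interval around 0. A *pair step* chooses one of the two ends of this interval, with probabilities that make $\mathbb E[t]=0$. At least one of $e,f$ becomes integral.

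Vertex $v$ pairs up its fractional edges, leaving at most one unpaired, and performs a pair step on each pair. It repeats this $\ell=\lceil\log_2D\rceil$ times. Then at most one of its edges is fractional. We park that edge and charge it to $v$.

Let $\xi_e$ be the total change on edge $e$, and put $r_0=\partial\xi$. By construction, $r_0$ vanishes at low vertices.

**Concentration.** Fix a vector $c\in\mathbb R^{E(F)}$ and expose the rounding steps one at a time. The current value of $\langle c,\xi\rangle$ is a martingale. A pair step changes it by at most $|c_e|+|c_f|$, and each edge takes part in at most $\ell$ steps. The squares of the increment bounds therefore always sum to at most $2\ell\|c\|_2^2$. Lemma A.2 gives
$$\Pr\big[\,|\langle c,\xi\rangle|>D^\delta\|c\|_2\,\big]\le2\exp\!\big(-D^{2\delta}/(4\ell)\big)\le\tfrac14\exp(-D^\delta).\tag{2}$$

For a nonnegative vector $\gamma$ on the vertices, the coefficient of $\xi_{uv}$ in $\langle\gamma,r_0\rangle$ is $\pm(\gamma(u)-\gamma(v))$. The squares of these coefficients sum to at most $D\|\gamma\|_2^2$. Thus, with the failure probability in (2),
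$$|\langle\gamma,r_0\rangle|\le D^{1/2+\delta}\|\gamma\|_2.\tag{3}$$

**Two diffusion steps.** First, each high vertex $v$ transfers $r_0(v)/\deg_H(v)$ along each of its edges in $H$. A vertex $a$ receives in total
$$r_1(a)=\sum_{v\in N_H(a),\ v\text{ high}}\frac{r_0(v)}{\deg_H(v)}.$$
Second, each relay $a$ transfers $r_1(a)/\deg_H(a)$ along each of its edges in $H$. A vertex $w$ receives in total
$$r_2(w)=\sum_{a\in N_H(w),\ a\text{ relay}}\frac{r_1(a)}{\deg_H(a)}.$$
Let $z'$ be the result. The net flow has changed by $r_2(w)$ if $w$ is a relay, and by $r_1(w)+r_2(w)$ otherwise.

**Bad events.** Each of $r_0(w)$, $r_1(w)$ and $r_2(w)$ has the form $\langle\gamma,r_0\rangle$, where $\gamma\ge0$ depends only on $F$, $H$ and $w$.

- For $r_0(w)$, we have $\|\gamma\|_2=1$.
- For $r_1(w)$, (1) gives $\|\gamma\|_2\le2D^{2\delta-1}\sqrt{\deg_H(w)}$.
- For $r_2(w)$, we have $\gamma(v)\le2D^{12\delta-2}\operatorname{codeg}_F(v,w)$. Hence $\|\gamma\|_2\le2D^{12\delta-2}\sqrt{W_F(w)}\le3D^{12\delta-0.6}$.

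By (2) and (3), the following four bounds hold at $w$ except with probability $\exp(-D^\delta)$:
$$\begin{aligned}|r_0(w)|&\le D^{1/2+\delta},&|r_1(w)|&\le2D^{3\delta}\sqrt{\deg_H(w)/D},\\ |r_2(w)|&\le3D^{13\delta-0.1},&\sum_{e\ni w}\xi_e&\le D^{1/2+\delta}.\end{aligned}\tag{4}$$

Regard the entire outcome at a low vertex as one variable, and place the variable of an edge between high vertices at one of its endpoints. Then (4) depends only on variables within distance 3 of $w$. By Corollary 2.3, we can make (4) hold at all vertices.

**Correctness.** By (1) and (4), the two diffusion steps change an edge of $H$ by at most
$$4D^{3\delta-1/2}+4D^{13\delta-1}<\theta^2.$$
So its value stays strictly between 0 and 1, and $z'$ is a flow.

If $w$ is not a relay, then $|r_1(w)|\le2D^{-2\delta}$. Also $|r_2(w)|\le3D^{-2\delta}$ for every $w$, because $15\delta\le0.1$. This proves the first claim.

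A fractional edge that is not parked lies in $H$ or joins two low vertices. The second claim follows from (1) at high vertices and from the degree bound at low vertices.

Finally, if all entries of $z$ are at most $\theta$, the number of edges at $w$ with value 1 is at most $\sum_{e\ni w}(z_e+\xi_e)\le\theta D+D^{1/2+\delta}\le2D^{1-\delta}$. ∎

*Proof of Lemma 3.1.* Apply Lemma 3.2. In $F_2$, split every vertex into two copies, one holding the edges charged to it and one holding its other edges. Call the resulting graph $F_2'$. Every edge of $F_2'$ has an endpoint of degree at most $4\sqrt D$, so at most $4D^{3/2}$ walks of length two start at any node. Hence
$$W_{F_2'}(w)\le D\sum_v\operatorname{codeg}_{F_2'}(v,w)\le4D^{5/2}\le2D^{2.8}.$$

We process $F_1$ and $F_2'$ separately. Reverse edges so that all values are at most $1/2$. Set all values of at most $\theta^{400}=D^{-2}$ to zero, which changes each net flow by at most $1/D$. Divide the other edges into 399 classes:

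- Class 0 contains the edges with $x_e>\theta^2$.
- For $1\le j\le398$, class $j$ contains the edges with $\theta^{j+2}<x_e\le\theta^{j+1}$.

On class $j$, apply Lemma 3.3 to $z=x/\theta^j$ and set $x'=\theta^jz'$. The hypothesis on closed walks is inherited by subgraphs. For $j\ge1$, an edge with $z'_e=1$ is still fractional in $x'$, but the third claim of Lemma 3.3 bounds the number of such edges. So each class leaves at most $4D^{1-\delta}$ unparked fractional edges at each node.

An original vertex is represented by one node in $F_1$ and two in $F_2'$. Summing over these nodes and all classes, its error is at most $6000D^{-2\delta}\le D^{-\delta}$. It has at most $4800D^{1-\delta}\le D^{1-\delta/2}$ unparked fractional edges, and it is charged at most 1200 parked edges. ∎

### 3.4 Rounding the Remaining Edges

An $a$-charged graph may still have vertices of huge degree, so we cannot apply Theorem 2.4 to it directly. We start with a simple rounding step.

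**Observation 3.4.** *If the fractional edges are $a$-charged, then in $O(1)$ rounds all values can be rounded to multiples of $2^{-m}$, for any integer $m\ge0$, while changing each net flow by at most $(a+1)2^{-m}$.*

*Proof.* Each vertex goes through the edges of which it is the free endpoint. It rounds each one up or down, so that the change in its own net flow opposes the change accumulated so far. The accumulated change stays at most $2^{-m}$ in absolute value. The edges charged to the vertex contribute at most $a2^{-m}$ more. ∎

**Lemma 3.5.** *Let $x$ be a flow whose fractional edges form a simple $a$-charged graph. Suppose that some vertices have integer targets $b(v)$ with $|\partial x(v)-b(v)|\le1/32$. In $\operatorname{poly}(a,\log\log n)$ rounds, one can round the fractional edges to obtain an integral flow $X$ with $|\partial X(v)-b(v)|\le1$ at all these vertices.*

*Proof.* The *error* of a vertex with a target is its current net flow minus $b(v)$. Apply Observation 3.4 with $m=\lceil\log_2(32(a+1))\rceil$. All errors are then at most $1/16$ in absolute value.

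**Bounding the degree.** Each vertex sorts the fractional edges of which it is the free endpoint by direction and value. There are fewer than $2^{m+1}$ types. As long as it has $2^m$ edges of one type, it moves them to a new copy of itself, called a *rigid node*.

The resulting graph $K$ of fractional edges is simple and has maximum degree at most $B=\max\{D_0,\,a+2^{2m+1}\}=O(a^2)$. Every rigid node has integer net flow, and no two rigid nodes are adjacent. We will never change the net flow of a rigid node. So the error of a vertex changes only through its one non-rigid node, which we identify with the vertex.

**Removing one bit.** Suppose all values are multiples of $u=2^{-j}$, where $j\ge1$. Call an edge *odd* if its value is an odd multiple of $u$. A rigid node has an even number of odd edges. At a vertex with a target, the number of odd edges has the parity of its error divided by $u$.

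Choose a set of *protected* nodes that contains all rigid nodes and in which every node has an even number of odd edges. Pair up the odd edges at each protected node. This partitions the odd edges into open and closed trails. Suppose all of them have length at most $L$.

Orient the closed trails cyclically, and likewise the open trails whose two ends coincide. Replace each other trail by a single edge, and orient the resulting multigraph by Theorem 2.4. Now add $u$ to each odd edge that is oriented in its reference direction, and subtract $u$ from the other odd edges. All values become multiples of $2u$ in $[0,1]$. The net flow changes

- by 0 at protected nodes,
- by $\pm u$ at nodes with an odd number of odd edges, and
- by at most $2u$ in absolute value elsewhere.

This takes $O(LB^2\log\log n)$ rounds.

**The low-order bits.** For $j=m,\dots,3$, protect only the rigid nodes, so that $L=2$. The total change at any vertex is less than $\sum_{j\ge3}2^{1-j}=1/2$. Afterwards every error is a multiple of $1/4$ of absolute value less than $9/16$, and hence at most $1/2$.

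**The bit $u=1/4$.** Let $S$ be the set of vertices with error $\pm1/2$. Each has an even number of odd edges. Pair up the odd edges at all rigid nodes and all nodes of $S$, and put $L=B^8$. We claim that we can find $Y\subseteq S$ such that

1. distinct nodes of $Y$ have distance at least 3 in $K$, and
2. every segment of $L$ consecutive edges of a trail has an interior node in $Y$.

Mark each node of $S$ with probability $1/(2B^2)$. Let $Y$ consist of the marked nodes with no other marked node within distance 2. This ensures the first property, and each node of $S$ lies in $Y$ with probability at least $1/(4B^2)$.

At least $(L-2)/2$ interior positions of a segment belong to $S$, and each node occurs at most $B/2$ times among them. A ball of radius 4 has at most $2B^4$ nodes. So the interior contains at least $(L-2)/(2B^5)\ge B^3/4$ nodes of $S$ at pairwise distance greater than 4. Their memberships in $Y$ are independent, and the segment violates the second property with probability at most $\exp(-B/16)$.

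Each node lies on at most $BL$ segments, so these events have dependency degree $B^{O(1)}$. Since $B\ge D_0$, Theorem 2.2 applies. It finds $Y$ in $L\cdot\operatorname{poly}(\log\log n)$ rounds, which proves the claim.

Now remove the bit $1/4$, protecting the rigid nodes and $S\setminus Y$ with the pairings already chosen. By the second property, all trails have length at most $L$. An error 0 changes by at most $1/2$, and an error $\pm1/4$ changes by exactly $\pm1/4$. Hence all errors outside $Y$ have absolute value at most $1/2$, and those in $Y$ have absolute value at most 1.

**The bit $u=1/2$.** Protect the rigid nodes and the vertices with error $\pm1$. The latter have an even number of odd edges and lie in $Y$. By the first property, and because $K$ is simple, the interior of a trail contains at most one of them. So every trail has at most four edges. An error 0 changes by at most 1, an error $\pm1/2$ changes by $\pm1/2$, and an error $\pm1$ does not change. All values are now integral, and all errors have absolute value at most 1. ∎

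### 3.5 The Algorithm

> **Algorithm 1: Flow rounding**
>
> **Input:** a directed multigraph and $x\in[0,1]^E$.
>
> 1. Apply Observation 2.1 to each set of parallel edges. Set $D\leftarrow\min\{\Delta,n\}$.
> 2. While $D\ge D_0$, apply Lemma 3.1 to the unparked fractional edges and set $D\leftarrow D^{1-\delta/2}$.
> 3. For each original vertex $v$, set $b(v)=\lceil\partial x(v)\rceil$, using the input flow $x$. Add an edge of value $b(v)-\partial x(v)$ from $v$ to a new virtual leaf.
> 4. Apply Lemma 3.5 with targets $b$, and delete the virtual leaves.

*Proof of Theorem 1.2.* After Step 1, the fractional edges form a simple graph. Each stage multiplies $\log D$ by $1-\delta/2$, so there are $O(\log\log n)$ stages.

Since $D_0$ is large, the error bound $D^{-\delta}$ at least doubles from one stage to the next. The total error of Step 2 is therefore at most $2D_0^{-\delta}\le1/32$ at each vertex.

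Charge the remaining unparked edges arbitrarily, and charge each new edge to its leaf. All fractional edges are then $a$-charged for some $a=O(\log\log n)$. Lemma 3.5 applies, with no targets at the leaves, and the total runtime is $\operatorname{poly}(\log\log n)$.

Let $g\in\{0,1\}$ be the final value of the new edge at $v$. After deleting this edge,
$$b(v)-1-g\le\partial X(v)\le b(v)+1-g.$$
If $\partial x(v)$ is an integer, the new edge had value 0 throughout, so $g=0$. Otherwise $b(v)=\lfloor\partial x(v)\rfloor+1$. In both cases the claimed bounds follow. ∎

*Proof of Theorem 1.1 (directed).* Choose arbitrary reference directions and round $x\equiv1/2$. Keep the direction of $e$ if $X_e=1$, and reverse it otherwise. The out-degree of $v$ minus its in-degree equals $2(\partial X(v)-\partial x(v))$.

If $\deg(v)$ is even, then $\partial x(v)$ is an integer, and the discrepancy is at most 2. Otherwise $\partial x(v)$ lies halfway between two integers, and the discrepancy is at most 3. ∎

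*Proof of Theorem 1.3.* Stop Step 2 as soon as $D<\max\{D_0,(\ln n)^{2/\delta}\}$. Until then, every use of Corollary 2.3 is plain sampling, so each of the $O(\log\log\Delta)$ stages takes $O(1)$ rounds. The remaining fractional edges are $\operatorname{poly}(\log n)$-charged. Finish with Observation 3.4 for $m=0$. ∎

## 4 Undirected Degree Splitting

Flow rounding also produces subgraphs with prescribed degrees.

**Theorem 4.1.** *Given an undirected multigraph and $x\in[0,1]^E$, one can compute w.h.p. in $\operatorname{poly}(\log\log n)$ rounds an edge set $R$ such that $\big|\deg_R(v)-\sum_{e\ni v}x_e\big|<4$ for every $v$.*

*Proof.* Direct the edges arbitrarily. Split each vertex into one copy holding its outgoing edges and one holding its incoming edges. At each copy, the net flow is, up to sign, the sum of the incident values. Theorem 1.2 changes each of these two sums by less than 2. Let $R=\{e:X_e=1\}$. ∎

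*Proof of Theorem 1.1 (undirected).* Use this construction with $x\equiv1/2$, and color $R$ red and the other edges blue. The error at each copy is at most $3/2$. So each copy has discrepancy at most 3, and each vertex has discrepancy at most 6. ∎

## 5 Applications

### 5.1 Multi-Way Splitting

Recursion gives a two-sided guarantee on every multigraph.

**Corollary 5.1.** *For $2\le k\le\operatorname{poly}(n)$, the edges of any multigraph can be partitioned w.h.p. in $\log k\cdot\operatorname{poly}(\log\log n)$ rounds into $k$ parts such that every vertex $v$ has $\deg(v)/k\pm12$ edges in each part.*

*Proof.* Suppose an edge set must be divided into $g\ge2$ parts. Apply Theorem 4.1 with $x\equiv\lfloor g/2\rfloor/g$. Recurse in parallel on $R$ with $\lfloor g/2\rfloor$ parts and on its complement with $\lceil g/2\rceil$ parts.

Consider the degree of $v$ divided by the number of parts still to be formed. Passing to a subproblem with $g'$ parts changes this ratio by less than $4/g'$. Since $g'\le2g/3$ at each level and the last value is $g'=1$, the total change is at most $4\sum_{i\ge0}(2/3)^i=12$. ∎

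To remove the factor $\log k$, we replace all but $O(\log\log n)$ levels by a constant-round procedure. A few vertices, called hubs, absorb the errors of all the others. They then correct their own errors, which barely affects any other vertex because hubs are rare.

**Lemma 5.2.** *Let $G$ be a simple $\Delta$-regular graph. Let $p_1,\dots,p_k$ be a probability vector with $k\le\Delta$ and $\max_ip_i\le2\min_ip_i$. In $O(1)$ rounds, one can color the edges so that w.h.p. every vertex has $p_i\Delta\pm O(\log n)$ edges of color $i$, for every $i$.*

*Proof.* Put $d_i=p_i\Delta$, $d=\min_id_i$ and $\tau=\lceil c\sqrt{d\ln n}\,\rceil$, where $c$ is a large constant. If $d<200\tau$, then $d=O(\log n)$, and independent random colors suffice. Otherwise put $\sigma=2\tau/d\le1/100$. Then
$$\tau\ge200c^2\ln n,\qquad2c^2\ln n\le\sigma\tau\le8c^2\ln n.$$
Fix integers $\hat d_i\in\{\lfloor d_i\rfloor,\lceil d_i\rceil\}$ that sum to $\Delta$. Each concentration statement below holds w.h.p. for all vertices and colors, by Lemma A.1 unless stated otherwise.

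**Choosing hubs.** Each vertex becomes a hub with probability $\sigma$. The number $h_v$ of hub neighbors of $v$ lies in $[\sigma\Delta/2,\,2\sigma\Delta]$, so $\tau\le p_ih_v\le8\tau$. Fix such a set of hubs.

**Balancing the other vertices.** Color each edge between two non-hubs independently according to $p$. For a non-hub $v$, write the number of these edges of color $i$ as $p_i(\Delta-h_v)-f_i(v)$. Then $|f_i(v)|\le\tau$.

So $v$ lacks $p_ih_v+f_i(v)\in[0,9\tau]$ edges of color $i$ to reach $d_i$, and these deficits sum to $h_v$. It rounds the deficits up or down, preserving their sum, and assigns the resulting multiset of colors to its $h_v$ hub edges in uniformly random order. Its count in each color is now within 1 of $d_i$. Edges between two hubs are colored independently according to $p$.

**The counts at a hub.** Condition on the colors of the edges between non-hubs. Since $G$ is simple, the edges at a hub $t$ then receive independent colors. The expected number of color $i$ is
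$$d_i+\sum_v\frac{f_i(v)}{h_v}\pm\sum_v\frac1{h_v},$$
where the sums run over the non-hub neighbors of $t$. The last sum is at most $2/\sigma=d/\tau\le\tau/4$.

The middle sum is a centered linear form in at most $\Delta^2$ independent indicators, with coefficients of absolute value at most $4/(\sigma\Delta)$. By Lemma A.2, it exceeds $\tau/4$ in absolute value with probability at most $2\exp(-\sigma^2\tau^2/512)$.

The actual count is within $\tau/4$ of its conditional expectation. Thus the number $m_i(t)$ of edges of color $i$ at $t$ satisfies $|m_i(t)-\hat d_i|\le\tau$. At most $16\tau$ of these edges lead to hubs, so at least $d/2$ lead to non-hubs.

**Balancing the hubs.** For each $i$, hub $t$ uncolors $m_i(t)-\hat d_i+\tau\in[0,2\tau]$ edges, chosen uniformly among its edges of color $i$ to non-hubs. This uncolors $k\tau$ edges in total. It recolors them uniformly at random so that every color is used exactly $\tau$ times. Now $t$ has exactly $\hat d_i$ edges of color $i$.

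Each edge is uncolored with probability at most $4\tau/d=2\sigma$, and its new color is then uniform. A non-hub $v$ therefore loses at most $18\sigma\tau$ edges of color $i$ in expectation. Using $\Delta/k\le2d$, it gains at most $2\sigma h_v/k\le16\sigma\tau$ in expectation. Its edges are recolored by distinct hubs, and hence independently. So both numbers are $O(\log n)$ w.h.p. ∎

*Proof of Theorem 1.4.* We may assume $\Delta\le n$. To make $G$ regular, take $2\Delta$ disjoint copies of it, and join the copies of each vertex $v$ by a simple $(\Delta-\deg(v))$-regular bipartite graph. The result is simple and $\Delta$-regular, has $\operatorname{poly}(n)$ vertices, and can be simulated with no overhead. We split this graph and restrict the result to one copy of $G$. Upper bounds survive the restriction, and vertices of degree $\Delta$ lose no edges.

The first part is Lemma 5.2 with uniform $p$.

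For the second part, let $q=\lceil\log n\rceil$. If $k<2q$, use Corollary 5.1. Otherwise divide the $k$ colors into groups of sizes $g_i\in[q,2q]$, and apply Lemma 5.2 with $p_i=g_i/k$. Then split the edges of each group $i$ into $g_i$ parts by Corollary 5.1, in $\operatorname{poly}(\log\log n)$ rounds. Every resulting degree is
$$\frac{g_i\Delta/k\pm O(\log n)}{g_i}\pm12=\frac\Delta k\pm O(1).\qquad∎$$

### 5.2 Edge Coloring

**Corollary 5.3.** *Let $\alpha\ge1$ and $\beta\ge0$ be constants. Suppose that simple graphs of maximum degree $d$ can be edge colored with $\alpha d+\beta$ colors in $T(d,n)$ rounds. Then for every $\varepsilon\in(0,1)$, simple graphs can be edge colored w.h.p. with $(\alpha+\varepsilon)\Delta+\beta$ colors in $\operatorname{poly}(\log\log n)+T(O(\varepsilon^{-1}),n)$ rounds.*

*Proof.* Let $\kappa\ge1$ be the constant from Theorem 1.4, and put $k=\lfloor\varepsilon\Delta/(\alpha\kappa+\beta)\rfloor$. If $k\le1$, then $\Delta=O(\varepsilon^{-1})$ and we run the given algorithm directly. Otherwise split the graph into $k$ parts of maximum degree $\Delta/k+\kappa=O(\varepsilon^{-1})$, and color them in parallel with disjoint palettes. This uses at most $\alpha\Delta+k(\alpha\kappa+\beta)\le(\alpha+\varepsilon)\Delta$ colors. ∎

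## A Complementary Lemmas

**Lemma A.1 (Chernoff bound).** *If $Z$ is a sum of independent indicator variables with $\mathbb E[Z]\le\mu$, then $\Pr[|Z-\mathbb E[Z]|\ge t]\le2\exp(-t^2/(2\mu+t))$ for every $t>0$.*

**Lemma A.2 (Azuma's inequality with predictable bounds).** *Let $M_0=0,M_1,\dots,M_T$ be a martingale with $|M_i-M_{i-1}|\le\beta_i$, where $\beta_i$ is determined before step $i$. If $\sum_i\beta_i^2\le V$ always holds, then $\Pr[|M_T|>t]\le2\exp(-t^2/(2V))$.*

*Proof.* By Hoeffding's lemma, $\exp\big(sM_i-\frac{s^2}2\sum_{j\le i}\beta_j^2\big)$ is a supermartingale for every real $s$. Apply Markov's inequality with $s=\pm t/V$. ∎
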